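\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\bv}{\mathbf v}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}

\title{Ricci solitons arbitrarily close to Einstein metrics}
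\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no gap separates Einstein metrics from non-trivial compact Ricci solitons, even under bounds on curvature and diameter.
On $\#_3(\Sp^2\times\Sp^3)$, we construct sequences of Einstein metrics and of non-Einstein shrinking solitons, with bounded curvature and diameter, whose differences tend to zero with all derivatives.
Consequently, no pinching of the Ricci tensor forces a compact soliton to be Einstein in dimension $5$ or in any dimension $n\geq7$.
The metrics have cohomogeneity two.
They come from a crossing between an Einstein branch and a soliton branch of toric metrics with cone angles.
\end{abstract}

\maketitle

\section{Introduction}

A Ricci soliton is a metric satisfying $\Ric+\frac12\cL_Vg=\lambda g$ for a vector field $V$ and a constant $\lambda$.
On a closed manifold, $V$ can be taken to be a gradient \cite{Pe}, and the metric is Einstein unless $\lambda>0$ and the dimension is at least four \cite{Ha,Iv}.
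The classical non-Einstein examples are the K\"ahler solitons of Koiso, Cao, and Wang--Zhu \cite{Ko2,Ca,WZ}, together with products.
Buttsworth--Wood recently found an irreducible non-K\"ahler example in dimension eight \cite{BW}.

Several results indicate that a non-trivial soliton must stay away from the Einstein condition.
In the K\"ahler case, the Futaki invariant separates the two, and H.~Li obtained gap theorems for the Ricci tensor \cite{Li}.
In the Riemannian case, Futaki--Sano proved that a non-trivial soliton has diameter bounded below \cite{FS}.
Fern\'andez-L\'opez--Garc\'ia-R\'io proved gap theorems for the Ricci tensor whose thresholds depend on the soliton potential \cite{FG}.
Catino's pinching theorem has a dimensional threshold, but also requires the Weyl tensor to be small \cite{Cat}.

The local version of this problem, whether an Einstein metric can be approached by non-Einstein solitons, was studied by Podest\`a--Spiro and Kr\"oncke \cite{PS,Kr}.
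This can only happen if $2\lambda$ is an eigenvalue of the Laplacian.
It has been ruled out in basic cases where that eigenvalue occurs, such as $\C\mathbb P^n$ and $\Sp^2\times\Sp^2$ \cite{Kr,LZ,SZ}.

These results leave open whether there is a uniform gap:
\begin{equation}\label{question}
\begin{tabular}{l}
is there $\delta(n)>0$ such that every closed $n$-dimensional shrinking soliton\\
with $|\Ric-\lambda g|\leq\delta(n)\lambda$ is Einstein?
\end{tabular}
\end{equation}
We show that the answer is negative.
It remains negative if $\delta$ may depend on bounds for curvature and diameter, and if the soliton is required to be close to an actual Einstein metric.
We normalize $\lambda=2$ throughout.

\begin{theorem}\label{thm:main}
The manifold $\#_3(\Sp^2\times\Sp^3)$ carries sequences of metrics $e_j,g_j$ and functions $f_j$ with
\[
\Ric(e_j)=2e_j,\qquad \Ric(g_j)+\nabla^2f_j=2g_j,
\]
such that:
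\begin{enumerate}
\item[(i)] no $g_j$ is Einstein;
\item[(ii)] the diameters of $e_j$ and $g_j$, their curvatures, and each covariant derivative of their curvatures are bounded independently of $j$;
\item[(iii)] $\|g_j-e_j\|_{C^k(e_j)}\to0$ and $\|df_j\|_{C^k(e_j)}\to0$ for every $k$.
\end{enumerate}
\end{theorem}

Taking products with a round sphere of Einstein constant $2$ gives the following.

\begin{corollary}\label{cor:gap}
Let $n=5$ or $n\geq7$.
There are a closed simply connected $n$-manifold and a constant $C$ such that, for every $k$ and every $\delta>0$, the manifold carries a non-Einstein shrinking soliton with
\[
|\Rm|\leq C,\qquad \operatorname{diam}\leq C,\qquad \|\Ric-2g\|_{C^k}<\delta.
\]
In particular, the answer to \eqref{question} is negative in these dimensions.
\end{corollary}

The metrics are invariant under a three-torus whose orbit space is a hexagon.
Each edge carries a \emph{rod vector}, which generates the circle collapsing there.
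Allowing arbitrary real rod vectors $\bv$ gives spaces $M_\bv$ that are locally, but in general not globally, smooth manifolds (see Section~\ref{subsec:toric}).
In this larger class, the two equations have branches of solutions that cross.

\begin{theorem}\label{thm:crossing}
There are a smooth curve $\bv(\alpha)$ of rod data on the hexagon, defined for $\alpha$ near some $\alpha_*$, and continuous families of Einstein metrics $e_\alpha$ and Ricci solitons $g_\alpha$ on $M_{\bv(\alpha)}$, with $\lambda=2$, such that $e_{\alpha_*}=g_{\alpha_*}$.
For $\alpha\neq\alpha_*$:
\begin{enumerate}
\item[(i)] $g_\alpha$ is not Einstein;
\item[(ii)] for all $\bv$ near $\bv(\alpha)$, the space $M_\bv$ carries an Einstein metric and a soliton with $\lambda=2$, which converge smoothly to $e_\alpha$ and $g_\alpha$ as $\bv\to\bv(\alpha)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} follows because the rod data of closed manifolds are dense.
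Closing up a continuous family of local metrics at rational parameters is a familiar device for Einstein metrics \cite{WaZi,HSY,CLPP}.
To produce the crossing, we glue a Ricci-flat C-metric into the product of $\Sp^3$ with a two-dimensional conical soliton.
The analysis follows the desingularization method of Biquard \cite{Bi}; obstructions to desingularizing solitons appear in work of Deruelle--Ozuch \cite{DO}.
The closest construction is that of Li--Sun \cite{LS}, who glue conical asymptotically Euclidean metrics into toric Einstein four-manifolds.
As in their work, a cone angle is varied to cancel the obstruction coming from the scale of the bubble.
Here there is a second obstruction, and its sign is decided by comparing the renormalized volume of the bubble, in the sense of Biquard--Hein \cite{BH}, with its curvature at infinity.

Our examples also bear on the question about dimension five in \cite{ELM}, but our concern is their proximity to Einstein metrics.
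Their volumes tend to zero.
We do not decide whether one fixed Einstein metric on a closed manifold can be a limit of non-Einstein solitons, nor do we answer \eqref{question} for $n=4,6$.

\section{Reduction of the soliton equation}

\subsection{Toric metrics with real rod vectors}\label{subsec:toric}

Let $\Omega$ be a compact polygon, regarded as a manifold with corners, with cyclically ordered edges $E_i$.
\emph{Rod data} $\bv=(v_i)$ consist of vectors spanning $\R^3$ such that $v_i$ and $v_{i+1}$ are linearly independent.
A tensor on $\Omega^\circ\times\R^3$ is \emph{invariant} if it is preserved by the translations of $\R^3$ and by $-\mathrm{id}_{\R^3}$.
Thus, invariant vector fields are tangent to $\Omega$, and invariant metrics make the two factors orthogonal.

Near the vertex $E_i\cap E_{i+1}$, take coordinates $s_1,s_2\geq0$ on $\Omega$ vanishing on these two edges, complete $v_i,v_{i+1}$ to a basis by a vector $w$, and use the chart
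\[
(s_1,s_2;\ \theta_1v_i+\theta_2v_{i+1}+\theta_3w)\longmapsto(\sqrt{s_1}e^{i\theta_1},\sqrt{s_2}e^{i\theta_2},\theta_3)\in\C^2\times\R .
\]
Along an edge, use the analogous chart with values in $\C\times\R^3$.
A tensor \emph{on $M_\bv$} is an invariant tensor that extends across the axes in these charts, where its regularity is also measured.
For a smooth metric on $M_\bv$, the \emph{surface gravity} $\lim|\nabla|v_i||$ of the Killing field $v_i$ along $E_i$ equals $1$.
Integrals are taken over $\Omega^\circ\times[0,2\pi]^3$.

Each chart covers an ordinary manifold with a $\T^3$-action, and $\Omega$ is compact.
Using partitions of unity on $\Omega$, the Schauder estimates, the maximum principle, the divergence theorem, and the Fredholm alternative therefore hold on $M_\bv$ as on a closed manifold.
We use the same conventions in dimension four, with $\R^2$ in place of $\R^3$.

Nearby rod data can be compared as follows.
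For $\bv'$ near $\bv$, a partition of unity gives a smooth map $A_{\bv'}:\Omega\to GL_3(\R)$, affine in $\bv'$, with $A_\bv=\mathrm{id}$ and $A_{\bv'}v_i=v_i'$ near $E_i$.
In the vertex charts of $\bv$ and $\bv'$, the bundle map $\mathrm{id}_{T\Omega}\oplus A_{\bv'}$ has the form $\mathrm{id}+Y\otimes d\theta_3$ for a smooth vector field $Y$.
It is likewise smooth in the edge charts.
It therefore identifies the H\"older spaces of tensors on $M_\bv$ and $M_{\bv'}$, and geometric differential operators become smooth families in $\bv'$.

We call $\bv$ \emph{integral} if the $v_i$ generate a lattice $\Lambda$ and each pair $v_i,v_{i+1}$ is part of a basis of $\Lambda$.
In this case, the charts descend to an atlas of a closed manifold with an action of $\R^3/2\pi\Lambda$.
Tensors on $M_\bv$ are then tensors on this manifold.

\begin{lemma}\label{lem:dense}
Let $\Omega$ be a hexagon and let $c>0$.
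The integral rod data whose manifold is $\#_3(\Sp^2\times\Sp^3)$ and whose lattice has covolume less than $c$ are dense among all rod data.
\end{lemma}

\begin{proof}
Let $D$ be an odd integer with $|D|\leq N^5$, and forbid at most two residues modulo each of its $w$ prime factors.
By inclusion--exclusion, an interval of length $\eta N$ contains at least $\frac12\eta N3^{-w}-3^w$ allowed integers of each parity.
Since $3^w=N^{o(1)}$, this is positive for fixed $\eta>0$ and large $N$.

We use this to choose $u_i=(a_i,b_i,c_i)\in\Z^3$ with each coordinate within $\eta N$ of that of $Nv_i$.
First choose coprime pairs $(a_i,b_i)$ that are alternately $(1,0)$ and $(0,1)$ modulo $2$.
Then $D_i=a_ib_{i+1}-a_{i+1}b_i$ is odd.
Modulo a prime dividing $D_i$, we have $(a_{i+1},b_{i+1})\equiv l(a_i,b_i)$ with $l\not\equiv0$, and $u_i\times u_{i+1}\equiv0$ exactly when $c_{i+1}\equiv lc_i$.
We can thus choose $c_1,\dots,c_6$ successively so that every $u_i\times u_{i+1}$ is primitive.
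The data $(u_i/N)$ are integral.

The resulting manifold is the quotient of the moment-angle manifold of the hexagon by a freely acting three-torus.
The moment-angle manifold is $2$-connected and embeds in $\C^6$ with equivariantly trivial normal bundle \cite{BP}.
Hence the quotient is simply connected, $H_2=\Z^3$, $H^2=\Z^6/\Lambda^*$, and $w_2$ is the reduction of $(1,\dots,1)$.
This class vanishes because every $a_i+b_i$ is odd.
A closed simply connected spin five-manifold with $H_2=\Z^3$ is $\#_3(\Sp^2\times\Sp^3)$ \cite{Sm}.

Finally, all determinants $\det(v_i,v_j,v_l)$ of integral data are integer multiples of the covolume.
For bounded data of covolume at least $c$, their ratios take finitely many values, so such data are nowhere dense.
\end{proof}

\subsection{The functional}

For a metric $g$ and a function $f$ in dimension five, put $dm=e^{-f}dV_g$ and $\Delta_f=\Delta-\nabla_{\nabla f}$, and define
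\[
\cE=\Ric+\nabla^2f-2g,\qquad \cF=\tr\cE+\Delta_ff+4f,\qquad \cS(g,f)=\int(R+|df|^2+4f-6)\,dm .
\]
Perelman's first variation formula \cite{Pe} reads
\begin{equation}\label{eq:variation}
\dot\cS=-\int\langle\cE,\dot g\rangle\,dm+\int\cF\,(dm)^{\textstyle\cdot}.
\end{equation}
Let $L=\Delta_f+2\Rm$ act on symmetric two-tensors, with the convention $\Rm(g)=\Ric$.
This operator is self-adjoint with respect to $dm$.
Let $\cB h=\dv h-\frac12\nabla\tr h$ be the Bianchi operator.
Then DeTurck's computation shows that the linearization at $h=0$ of
\begin{equation}\label{eq:deturck}
h\longmapsto\Ric(g+h)+\tfrac12\cL_{\nabla f-\cB h}(g+h)-2(g+h)
\qquad\text{is}\qquad -\tfrac12Lh+\tfrac12(\cE h+h\cE).
\end{equation}
Every zero of this map is a soliton, whether or not $\cB h$ vanishes.

\subsection{Proof outline}

Section~\ref{sec:models} describes the two model spaces and the kernel of $L$ on each.
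In Section~\ref{sec:gluing}, we glue them and solve the soliton equation up to two obstructions, which we compute from an expansion of $\cS$.
We also give a criterion for the resulting metric to be Einstein.
In Section~\ref{sec:proofs}, this criterion shows that the last obstruction factors exactly.
One factor vanishes on the Einstein branch and the other on the soliton branch.

\section{The model geometries}\label{sec:models}

\subsection{A conical soliton times the three-sphere}

For small $|\alpha|$, define
\[
P(y)=4e^{\alpha y}\int_y^1se^{-\alpha s}\,ds,\qquad\text{so that}\qquad P'=\alpha P-4y.
\]
This function is positive between its simple zeros $y_-(\alpha)\approx-1$ and $1$.
The metric $g_\Sigma=P^{-1}dy^2+\frac14P\,d\theta^2$ has
\[
K=2-\tfrac\alpha2P'>0,\qquad\nabla^2y=\tfrac12P'g_\Sigma,\qquad\Delta_{\alpha y}\,y=-4y.
\]
It is the football soliton of \cite{Ha,Wu}, with potential $\alpha y$, and is round when $\alpha=0$.
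Write $g_{\Sp^3}=d\eta^2+\sin^2\eta\,d\psi^2+\cos^2\eta\,d\varphi^2$ and set
\begin{equation}\label{eq:background}
g_{\alpha,t}=g_\Sigma+e^{2ty}g_{\Sp^3},\qquad f_{\alpha,t}=(\alpha+3t)y .
\end{equation}
The orbit space is a rectangle, with rod vectors $\p_\theta$, $\p_\psi$, $|y_-|^{-1}\p_\theta$, $\p_\varphi$.
The measure $dm$ does not depend on $t$.
The warped product formulas give
\begin{equation}\label{eq:backgrounderror}
\cE=-3t^2dy^2+(2e^{-2ty}-2+4ty)e^{2ty}g_{\Sp^3}=O(t^2),\qquad\cF=\tr\cE .
\end{equation}
Integrating by parts with $(e^{-\alpha y}P)'=-4ye^{-\alpha y}$, we find $\int y^3dm=\frac12\int yP\,dm=\frac\alpha{16}\int P^2dm$.
Therefore, by \eqref{eq:variation},
\begin{equation}\label{eq:cubic}
-\p_t\cS(g_{\alpha,t},f_{\alpha,t})=24t^2\int y^3dm+O(t^3)=\alpha\,m_\alpha t^2+O(t^3),\qquad m_\alpha:=\frac32\int P^2dm>0.
\end{equation}

The first tensor in the next lemma is an analog of Koiso's infinitesimal deformations of products \cite{Ko1}.

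\begin{lemma}\label{lem:outerkernel}
For $(g_{\alpha,0},f_{\alpha,0})$, the kernel of $L$ is spanned by $y\,g_{\Sp^3}$ and $\nabla^2y$.
\end{lemma}

\begin{proof}
The operator preserves the mixed tensors, and the trace-free and pure trace tensors of each factor.
It equals $\Delta_f$ on mixed tensors, none of which is parallel.
On trace-free tensors of the two factors, it equals $\Delta_f-2K$ and $\Delta_f-2$.
It is thus injective on these three subbundles.

On $u\,g_{\Sp^3}$ and $u\,g_\Sigma$, it acts by $(\Delta_f+4)u$ and $(\Delta_f+2K)u$.
On $\Sigma$, both operators have top eigenvalue $4$, with positive eigenfunctions $1$ and $K$, respectively.
The first non-zero eigenvalue of $-\Delta$ on torus-invariant functions of $\Sp^3$ is $8$.
Hence an element of either kernel depends only on $y$.
It solves a second-order ODE and is regular at the singular point $y=1$, so it is unique up to scale.
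The solutions are $y$ and $P'$.
\end{proof}

\subsection{The C-metric}

Let $G(x)=x-x^3$.
On the punctured square $[0,1]^2\setminus\{0\}$, consider
\begin{equation}\label{eq:cmetric}
g_N=\frac1{(x_1+x_2)^2}\left(\frac{dx_1^2}{4G(x_1)}+G(x_1)\,d\theta^2+\frac{dx_2^2}{4G(x_2)}+G(x_2)\,d\psi^2\right).
\end{equation}
This is a Riemannian C-metric.
It is Ricci-flat, as one checks from the Ricci formulas for conformal products in \cite[\S2]{FT}.
It is smooth on the space $N$ with rod vectors $\p_\theta$, $\frac12\p_\psi$, $\frac12\p_\theta$, $\p_\psi$ along $x_1=0$, $x_2=1$, $x_1=1$, $x_2=0$, respectively.

Let $\mathcal W$ be the algebraic Weyl tensor on $\C^2$ that is invariant under $O(2)\times O(2)$ and has sectional curvature $1$ on the two coordinate lines.
It has sectional curvature $-\frac12$ on mixed planes.
Put $\gamma_{ij}=-\frac13\mathcal W_{ikjl}\xi^k\xi^l$, where $\xi\in\C^2$, and let $\rho=|\xi|$.
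The tensor $\gamma$ is trace-free, divergence-free, and \emph{tangential}, meaning that $\gamma(\xi,\cdot)=0$.
We write $g_E$ for the Euclidean metric.

\begin{lemma}\label{lem:asymptotics}
In suitable equivariant coordinates at infinity, $g_N=g_E+H+O(\rho^{-8})$, where $H$ is tangential, trace-free, and homogeneous of degree $-4$.
Moreover,
\begin{equation}\label{eq:invariants}
\int_{\Sp^3}\langle H,\gamma\rangle=\frac{\pi^2}3,\qquad\Vol(N\setminus\{\rho>\bar\rho\})=\frac{\pi^2}2\bar\rho^4-\frac{\pi^2}8+O(\bar\rho^{-4}).
\end{equation}
\end{lemma}

\begin{proof}
First take $\xi=(\sqrt{x_1}e^{i\theta},\sqrt{x_2}e^{i\psi})/(x_1+x_2)$.
Replacing $G(x)$ by $x$ in \eqref{eq:cmetric} gives $g_E$, which has the same volume form as $g_N$.
Thus $g_N=g_E+H^0+O(\rho^{-8})$ with $H^0$ of degree $-4$.
The omitted region $\{\max(x_1,x_2)>1\}$ has Euclidean volume
\[
\pi^2\iint\frac{dx_1\,dx_2}{(x_1+x_2)^4}=\pi^2\Big(\frac16+\frac16-\frac1{24}\Big)=\frac{7\pi^2}{24}.
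\]
Let $c_i=x_i/(x_1+x_2)$.
On the unit sphere, use the orthonormal frame whose last two vectors are parallel to $\p_\theta,\p_\psi$.
Then
\[
H^0_{\rho\rho}=c_1^3+c_2^3,\qquad H^0|_{T\Sp^3}=\operatorname{diag}(c_1c_2,-c_1^2,-c_2^2),\qquad\gamma=\tfrac16\operatorname{diag}(1,c_2-2c_1,c_1-2c_2).
\]
Hence $\langle H^0,\gamma\rangle=\frac13(c_1^3+c_2^3)$.
Since $c_1$ is uniformly distributed in $[0,1]$, we have $\int_{\Sp^3}(c_1^3+c_2^3)=\pi^2$.

Now pull back by $\xi\mapsto\xi+Y$, where $Y=\frac14\big(H^0(\xi,\cdot)+\frac16d(H^0(\xi,\xi))\big)$.
This field has degree $-3$ and $\xi\cdot Y=\frac16H^0(\xi,\xi)$.
Since $(\cL_Yg_E)(\xi,\cdot)=-4Y+d(\xi\cdot Y)$, the tensor $H=H^0+\cL_Yg_E$ is tangential.
The radial Ricci equation gives $(\p_\rho^2+2\rho^{-1}\p_\rho)\tr H=0$, so $\tr H=0$.
The pairing with $\gamma$ is unchanged, because $\langle\cL_Yg_E,\gamma\rangle=2\dv(\gamma Y)$ and $\gamma Y$ is tangent to spheres.
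The volume increases by the flux of $Y$, which is $\pi^2/6$.
As $\frac16-\frac7{24}=-\frac18$, this proves \eqref{eq:invariants}.
\end{proof}

We will need to change one cone angle.
Let $\zeta(x_1)$ equal $1$ near $x_1=1$ and $0$ for $x_1\leq\frac12$.
Define $g_{N,\beta}$ by multiplying the $dx_1^2$ term of \eqref{eq:cmetric} by $(1+\beta\zeta)^2$.
This metric is smooth when the rod vector along $x_1=1$ is $\frac{1+\beta}2\p_\theta$, and
\begin{equation}\label{eq:cone}
\int_NR(g_{N,\beta})\,dV=-4\pi^2\beta+O(\beta^2).
\end{equation}
Indeed, the derivative at $\beta=0$ is the outward flux of $\dv\dot g-d\tr\dot g$ through a small tube around $\{x_1=1\}$.
This surface has area $\pi/2$, so the tube of radius $s$ has area $2\pi^2s+O(s^2)$.
The flux density is $-2/s+O(1)$.

The standard theory of the Laplacian on asymptotically Euclidean ends \cite{Ba} applies to $N$.
Every invariant linear vector field $X_1$ on $\C^2$ therefore has a unique harmonic extension $X_N=X_1+O(\rho^{-3/2})$.
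Since $g_N$ is Ricci-flat, $\cL_{X_N}g_N$ lies in the kernel of $L_N=\Delta+2\Rm$.
Also, $\dv X_N$ is harmonic, and hence equals the constant $\dv X_1$.
When $X_1$ is the Euler field, we put
\[
o=2g_N-\cL_{X_N}g_N=O(\rho^{-5/2}).
\]
This tensor is non-zero, as otherwise $X_N$ would generate homotheties, which is impossible at a maximum of $|\Rm|$.
The following rigidity statement is of the type proved in \cite[Appendix~B]{LS}; we include a proof.

\begin{lemma}\label{lem:innerkernel}
An invariant symmetric tensor $h=O(\rho^{-3/2})$ on $N\times\R$ with $(\Delta+2\Rm)h=0$ is a multiple of $o$.
\end{lemma}

\begin{proof}
The components of $h$ along $\R$, its trace, and its divergence are harmonic and decay, so they vanish.
Thus $h$ solves the linearized Einstein equation on $N$.
The function $u=h(\p_\theta,\p_\psi)/(|\p_\theta||\p_\psi|)$ satisfies
\[
\Delta u=\big|\nabla\log(|\p_\theta|/|\p_\psi|)\big|^2u .
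\]
It tends to zero along the edges and at infinity, so $u=0$.

We use the Weyl form of the C-metric \cite{Bo,ER}.
A metric $e^{2U}d\theta^2+\varrho^2e^{-2U}d\psi^2+e^{2\nu}(d\varrho^2+dz^2)$ is Ricci-flat exactly when $U$ is harmonic as an axisymmetric function on $\R^3$ and $d\nu$ is a prescribed expression in $\varrho$ and $dU$.
For $z_1<z_2<z_3$, put $R_j=(\varrho^2+(z-z_j)^2)^{1/2}$ and $w_j=R_j+z-z_j$.
A family of solutions is
\begin{equation}\label{eq:weyl}
e^{2U}=\frac{w_1w_3}{w_2},\qquad e^{2\nu}=\frac{(R_1+R_2+z_2-z_1)^2(R_2+R_3+z_3-z_2)^2}{8R_1R_2R_3\,(R_1+R_3+z_3-z_1)^2}.
\end{equation}
The coordinate field vanishing along an edge has surface gravity $1$ on the two infinite edges, and
\begin{equation}\label{eq:gravity}
\frac{z_3-z_1}{z_2-z_1},\qquad\frac{z_3-z_1}{z_3-z_2}
\end{equation}
on the finite ones.
The metric $g_N$ is the member with $(z_j)=(-\frac12,0,\frac12)$, by the substitution
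\[
\varrho=\frac{\sqrt{G(x_1)G(x_2)}}{(x_1+x_2)^2},\qquad z=\frac{(x_1-x_2)(1+x_1x_2)}{2(x_1+x_2)^2}.
\]

Let dots denote variations along $g_N+sh$, where $U=\log|\p_\theta|$ and $\varrho=|\p_\theta||\p_\psi|$.
Then $\dot U$ and $\dot\varrho/\varrho$ are $O(\rho^{-3/2})$.
The form $dz={*}d\varrho$, with $*$ the Hodge star of the orbit space, is a constant linear combination of $\iota_{\p_\psi}{*_4}d\p_\theta^\flat$ and $\iota_{\p_\theta}{*_4}d\p_\psi^\flat$.
Its variation is therefore smooth on $N$, and it is closed by the linearized equation.
We obtain a smooth invariant primitive $\dot z=O(\rho^{1/2})$.
If $\dot z_j$ is its value at the $j$-th vertex, then $\dot z-\dot z_j=O(R_j)$, since $R_j$ is comparable to the squared distance from that vertex.

Set $Z=\dot\varrho\,\p_\varrho+\dot z\,\p_z$, which is smooth away from the vertices.
The variation $h-\cL_Zg_N$ preserves the Weyl form, so $\dot U-ZU$ is harmonic.
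Consider the harmonic function
\[
\dot U-ZU-\sum_j\dot z_j\p_{z_j}U=\dot U-\dot\varrho\,\p_\varrho U+\sum_j(-1)^j\frac{\dot z-\dot z_j}{2R_j}
\]
on the complement of the axis in $\R^3$.
It is bounded and tends to zero at infinity, so it vanishes.
Hence $h-\cL_Zg_N$ is the variation of \eqref{eq:weyl} in the direction $(\dot z_j)$, up to adding a constant to $\nu$.

Neither $h$ nor $\cL_Zg_N$ changes the surface gravities.
The infinite edges then show that the constant is zero, and \eqref{eq:gravity} gives $\dot z_2-\dot z_1=\dot z_3-\dot z_2$.
Suppose that $\dot z_1=\dot z_3$.
We may then normalize all $\dot z_j$ to be zero, so that $h=\cL_Zg_N$ and $\Delta Z=\cB h=0$.
The field $Z$ is bounded near the vertices and is $O(\rho^{-1/2})$ at infinity.
It therefore extends smoothly and vanishes.
Thus $h\mapsto\dot z_3-\dot z_1$ is injective, and the solution space is spanned by $o$.
\end{proof}

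\section{Gluing and obstructions}\label{sec:gluing}

\subsection{Approximate solutions}

Near the vertex $p=\{y=1,\eta=0\}$, write $g_{\alpha,t}=g^{(4)}+\phi^2d\varphi^2$, where $\phi=e^{ty}\cos\eta$.
At $p$, the metric $g^{(4)}$ has sectional curvatures $2+2\alpha$ and $e^{-2t}$ on the two coordinate lines, and $2t$ on mixed planes.
Its Weyl tensor there is consequently $W\mathcal W$, where
\begin{equation}\label{eq:W}
W=\tfrac13(2+2\alpha+e^{-2t}-4t).
\end{equation}
For $|\sigma|\leq1$, choose an invariant function $\omega$ with $\omega(p)=\sigma$ whose Hessian at $p$ makes the Ricci tensor of $\hat g=e^{-2\omega}g^{(4)}$ vanish at $p$.
In normal coordinates $\xi\in\C^2$ for $\hat g$, with $r=|\xi|$,
\[
\hat g=g_E+e^{2\sigma}W\gamma+O(r^4).
\]
We make these choices smoothly in $(\alpha,\sigma,t)$.
After pulling back \eqref{eq:background} by equivariant diffeomorphisms supported near $p$, we may assume that the chart $\{r\leq2r_0\}$ does not depend on the parameters.
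We call the resulting family the \emph{background}.

Let $g_b=\ve^2g_{N,\ve^2}$, and identify the end $\{\rho\geq\rho_0\}$ of $N$ with $\{r\geq\rho_0\ve\}$ by scaling.
Let $\chi_0(r)$ equal $1$ for $r\leq r_0$ and $0$ near $2r_0$.
Let $\chi_1(r/\ve)$ equal $0$ near $r=\rho_0\ve$ and $1$ for $r\geq2\rho_0\ve$.
Define
\[
\check g=g_E+\chi_0(g_b-g_E)+\chi_1(\hat g-g_E),\qquad\tilde u=u(p)+\chi_1(u-u(p))\quad\text{for }u=\omega,\phi,y,
\]
and extend these by $g_b$ and by constants over the compact core of $N$.
Our approximate solution is
\[
\tilde g=e^{2\tilde\omega}\check g+\tilde\phi^2d\varphi^2,\qquad\tilde f=(\alpha+3t)\tilde y,
\]
continued by the background outside the chart.
It is defined over a hexagon, with rod data
\begin{equation}\label{eq:rods}
\bv(\alpha)=\Big(\p_\theta,\ \tfrac12\p_\psi,\ \tfrac{1+\ve^2}2\p_\theta,\ \p_\psi,\ |y_-(\alpha)|^{-1}\p_\theta,\ \p_\varphi\Big).
\end{equation}
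These data do not depend on $\sigma$ or $t$.
Different values of $\alpha$ are compared as in Section~\ref{subsec:toric}, by identifications that are trivial near the bubble.

Extend $r$ to a positive function comparable to $\ve$ on the core and to $1$ outside the chart.
Except in Proposition~\ref{prop:expansion}, we take
\[
t=\tau\ve^2,\qquad|\alpha|\leq\alpha_0,\qquad|\sigma|\leq1,\qquad|\tau|\leq\tau_1,
\]
where $\tau_1$ is fixed, $\alpha_0$ is small, and $\ve\to0$.
All objects are smooth in the parameters, uniformly at each scale.
Accordingly, the $O$-estimates below also hold after differentiating in $(\alpha,\sigma,\tau)$, and the pointwise estimates in this subsection hold after applying $r\nabla$.

Let $\p$ denote $\p_\sigma$ or $\p_t$.
On the background, we have
\[
\p g=k+\cL_Xg,\qquad\p(dm)=\cL_X\,dm,
\]
where $k=0$ for $\p_\sigma$ and $k=2ye^{2ty}g_{\Sp^3}$ for $\p_t$.
The invariant vector field $X$ is supported near $p$ and satisfies $X=X_1+O(r^3)$ with $X_1$ linear.
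For $\p_\sigma$, the field $X_1$ is the Euler field.
Put $\tilde X=X_1+\chi_0(X_N-X_1)+\chi_1(X-X_1)$, extended by $X_N$ on the core, and define the approximate kernel elements
\[
T=\p\tilde g-\cL_{\tilde X}\tilde g .
\]
We denote them by $T_\sigma$ and $T_t$.
The tensor $T_\sigma$ vanishes outside the chart, and it converges to $e^{2\sigma}o$ at the scale of the bubble.
From now on, $\cE,\cF,L,\cB$, and $dm$ refer to $(\tilde g,\tilde f)$.

\begin{lemma}\label{lem:errors}
We have $\cE,\cF=O((\ve/r)^4)$ and $T,\nabla^2\tilde y=O(1)$.
Furthermore,
\[
LT,\ \langle\nabla^2\tilde y,T\rangle=O\big((\ve/r)^{5/2}+\ve^2\big),\qquad(\p-\cL_{\tilde X})\,dm=O\big(r^2(\ve/r)^{5/2}\big)\,dm .
\]
\end{lemma}

\begin{proof}
Rescale an annulus of radius $r$ to unit size, and write the data as constant coefficient data plus $\mathbf a+\mathbf b$.
Here $\mathbf a$ is the contribution of the bubble.
It is $O((\ve/r)^4)$, or $O((\ve/r)^{5/2})$ when $\tilde X$ is involved.
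The term $\mathbf b=O(r^2)$ is the contribution of the background, including the rescaled soliton constant.

After rescaling, each of $\cE$, $\cF$, $LT$, and $(\p-\cL_{\tilde X})dm$ is a smooth function $\Phi(\mathbf a,\mathbf b)$ of finite jets.
We have $\Phi(\mathbf a,0)=0$, since $g_N$ is Ricci-flat, $L_Ng_N=L_N\cL_{X_N}g_N=0$, and $\dv X_N=\dv X_1$.
Thus $\Phi(\mathbf a,\mathbf b)-\Phi(0,\mathbf b)=O(|\mathbf a||\mathbf b|)$.
The term $\Phi(0,\mathbf b)$ is the value on the background.
There $\cE,\cF=O(t^2)$ by \eqref{eq:backgrounderror}, $Lk=O(t)$ by Lemma~\ref{lem:outerkernel}, and $(\p-\cL_X)dm=0$.
Undoing the scaling gives the stated bounds for these quantities.

Similarly, $T$ and $\nabla^2\tilde y$ differ from $k$ and $\nabla^2y$ by $O(|\mathbf a|)$, and $\langle\nabla^2y,k\rangle=O(t)$.
Where $r$ is comparable to $\ve$, the rescaled data are within $O(\ve^2)$ of those of $N\times\R$.
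Where $r$ is comparable to $1$, they are within $O(|\mathbf a|)$ of the background.
This covers the core and the cutoff regions.
\end{proof}

\subsection{Solving up to obstructions}

Fix a non-zero invariant cutoff $\chi\geq0$, supported over the interior of the rectangle and away from the modifications near $p$.
Fix a compactly supported invariant cutoff $\chi_N\geq0$ over the interior of the orbit space of $N$, with $\chi_No\not\equiv0$.
Set
\[
\kappa_0=\chi\nabla^2y,\qquad\kappa_1=\chi y\,g_{\Sp^3},\qquad\kappa_2=\ve^2\chi_No .
\]
The pointwise norms of these tensors are bounded.
Let $\|h\|_{l,d}$ be the scale-invariant $C^{l,1/2}$ norm whose zeroth-order part is $\sup r^d|h|$.

\begin{lemma}\label{lem:linear}
For small $\ve$ and every $C^{0,1/2}$ tensor $q$, there are a unique $h$, orthogonal in $L^2(dm)$ to $\kappa_0,\kappa_1,\kappa_2$, and unique constants $\mu,a,b$ such that
\[
-\tfrac12Lh+\mu\nabla^2\tilde y-a\kappa_1-b\kappa_2=q .
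\]
They satisfy $\|h\|_{2,3/2}+|\mu|+|a|+\ve^{7/2}|b|\leq C\|q\|_{0,7/2}$, with $C$ independent of $\ve$.
\end{lemma}

\begin{proof}
The problem has index zero, so it suffices to prove the estimate.
Suppose that, along a sequence $\ve\to0$, its left side equals $1$ while $\|q\|_{0,7/2}\to0$.
We pass to limits in three regions.

Away from $p$, we obtain a solution of $-\frac12Lh+\mu\nabla^2y=a\kappa_1$ for $g_{\alpha,0}$.
It is $O(r^{-3/2})$, so its codimension four singularity is removable.
The two kernel elements in Lemma~\ref{lem:outerkernel} are pointwise orthogonal.
Pairing with them gives $\mu=a=0$, and orthogonality to $\kappa_0,\kappa_1$ then gives $h=0$.

On the bubble, $\ve^{3/2}h$ converges after rescaling to a tensor $h_\infty=O(\rho^{-3/2})$.
Its image under $\Delta+2\Rm$ is a non-zero constant times $(\lim\ve^{7/2}b)\chi_No$.
Pairing with $o=O(\rho^{-5/2})$ produces no boundary term, so $\ve^{7/2}b\to0$.
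Lemma~\ref{lem:innerkernel} and orthogonality to $\kappa_2$ give $h_\infty=0$.

At intermediate scales, the limit has harmonic components on $\R^4\setminus\{0\}$ bounded by $Cr^{-3/2}$, and so it vanishes.
Hence $\sup r^{3/2}|h|\to0$.
The Schauder estimates now give $\|h\|_{2,3/2}\to0$, a contradiction.
\end{proof}

We look for $g=\tilde g+h$, with $h$ orthogonal to the $\kappa_i$, such that
\begin{equation}\label{eq:modified}
\Ric(g)+\tfrac12\cL_Vg-2g=a\kappa_1+b\kappa_2,\qquad V=(\alpha+3t+\mu)\nabla\tilde y-\cB h .
\end{equation}
By \eqref{eq:deturck}, the left side equals $\cE-\frac12Lh+\mu\nabla^2\tilde y+Q$, where
\begin{equation}\label{eq:Q}
|Q|\leq C\big(|\cE||h|+|\mu|(|h|+|\nabla h|)+|h||\nabla^2h|+|\nabla h|^2+r^{-2}|h|^2\big).
\end{equation}
Lemma~\ref{lem:errors} gives $\|\cE\|_{0,7/2}\leq C\ve^{7/2}$.
On a ball $\|h\|_{2,3/2}+|\mu|\leq C\ve^{7/2}$, the map $Q$ has Lipschitz constant $O(\ve^2)$ in the norms of Lemma~\ref{lem:linear}.
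The contraction principle thus gives a solution of \eqref{eq:modified} with
\begin{equation}\label{eq:size}
\|h\|_{2,3/2}+|\mu|+|a|+\ve^{7/2}|b|=O(\ve^{7/2}).
\end{equation}
Differentiating the fixed point equation gives the same bound for the derivatives in $(\alpha,\sigma,\tau)$.
The equation is elliptic, so $g$ is smooth.

For fixed $\ve$, the linearization at this solution is invertible.
We transport $\tilde g$, $\tilde y$, the $\kappa_i$, and the orthogonality conditions to nearby rod data as in Section~\ref{subsec:toric}.
By the implicit function theorem, the solution of \eqref{eq:modified} then extends smoothly to all $\bv$ near $\bv(\alpha)$.
By elliptic regularity, it depends continuously on all parameters in every $C^k$ norm.

\subsection{Expansion of the functional}

Using \eqref{eq:W}, define
\begin{equation}\label{eq:theta}
\vartheta(\alpha,t)=W-\tfrac18\big(4f_{\alpha,t}(p)-6\big)=\frac74+\frac\alpha6-\frac72t+O(t^2).
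\end{equation}
The coefficient $\frac16=\frac23-\frac12$ of $\alpha$ is the difference of the contributions of the two quantities in \eqref{eq:invariants}.
Its positivity is what will make the two branches cross.

\begin{proposition}\label{prop:expansion}
For $t$ in a fixed neighborhood of $0$,
\[
\cS(\tilde g,\tilde f)=\cS(g_{\alpha,t},f_{\alpha,t})+2\pi^3\ve^4e^{-\alpha-2t}\big(\vartheta e^{4\sigma}-4e^{2\sigma}\big)+O(\ve^5)+t^2\,O(\ve^4|\log\ve|),
\]
where the $O$-terms obey the same bounds after differentiation in $(\alpha,\sigma,t)$.
\end{proposition}

\begin{proof}
In the chart, consider a metric $e^{2\omega}g'+\phi^2d\varphi^2$.
After integrating by parts and omitting the factor $2\pi$ from $\varphi$, the integrand of $\cS$ becomes
\[
(A\,R_{g'}+\tr_{g'}B+D)\,dV_{g'},\qquad A=\phi e^{2\omega-f},\qquad D=\phi e^{4\omega-f}(4f-6).
\]
Here $B=O(r^2)$ is quadratic in $d\omega,d\phi,df$.
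The discarded boundary terms are the same for the approximate solution and for the background.

Split the chart along the sphere $S=\{r=\ve^{1/2}\}$.
To each of the two integrals, add $2\int_SA\tr\II$, where $\II$ is taken with respect to the outward normal of that region; the added terms cancel.
Put $\Pi=\II-(\tr\II)g'|_S$, now always for the direction of increasing $r$.
The first variation in $g'$ of either augmented integral has the boundary term
\begin{equation}\label{eq:boundary}
\mp\int_S\big(A\,\Pi^{ij}\dot g'_{ij}-(\p_nA)\tr_S\dot g'\big),
\end{equation}
with the upper sign for the inner region, where $\p_n$ is the unit normal in the direction of increasing $r$.
Suppose that $g'=g_E+q$, with $q$ tangential, trace-free, and homogeneous of degree $d$.
To first order in $q$, the area element and mean curvature of $S$ are Euclidean, and
\begin{equation}\label{eq:momentum}
\Pi^{ij}=r^{-1}\big(-2g_E+(2+\tfrac d2)q\big)_{ij}\qquad\text{on }TS.
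\end{equation}

\smallskip
\noindent\textbf{The outer region.}
The functions agree with those of the background, and $\check g-\hat g=\chi_0(\ve^4H+O(\ve^8r^{-8}))$.
Terms at least quadratic in this difference contribute $O(\int_{\ve^{1/2}}^1\ve^8r^{-7}dr)=O(\ve^5)$.
The interior part of the first variation is $t^2O(\ve^4|\log\ve|)$, by \eqref{eq:backgrounderror}.
For the boundary part, apply \eqref{eq:momentum} with $q=e^{2\sigma}W\gamma$ and $d=2$.
By \eqref{eq:invariants}, it equals
\[
3A(p)e^{2\sigma}W\ve^4\int_{\Sp^3}\langle\gamma,H\rangle+O(\ve^5)=\pi^2A(p)e^{2\sigma}W\ve^4+O(\ve^5).
\]

\noindent\textbf{The inner region.}
We compare $g_b+\chi_1(\hat g-g_E)$ with $g_E+(\hat g-g_E)$, expanding in the $O(r^2)$ quantities $\hat g-g_E$ and $A-A(p)$.
The terms of second and higher order in these, together with $B$ and $D-D(p)$, give integrands of size $O(r^2)$.
They differ between the two metrics by $O(\ve^4r^{-2})$.
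Including the corresponding boundary terms, they contribute $O(\ve^5)$ to the difference.

The first-order terms have no interior part, because $g_b$ is Ricci-flat on the support of $\chi_1$.
For $q=\ve^4H$ we have $2+\frac d2=0$.
By \eqref{eq:boundary} and \eqref{eq:momentum}, the boundary terms of orders zero and one therefore agree for the two metrics up to $O(\ve^5)$.
By \eqref{eq:cone} and \eqref{eq:invariants}, the remaining difference is
\[
A(p)\int R_{g_b}\,dV+D(p)(\Vol_{g_b}-\Vol_{g_E})=-\Big(4\pi^2A(p)+\frac{\pi^2}8D(p)\Big)\ve^4+O(\ve^6).
\]

We add the two regions and use $\phi e^{-f}=e^{-\alpha-2t}$ at $p$.
All error terms are Taylor remainders of expressions smooth in the parameters, and $S$ is fixed, so the estimates may be differentiated.
\end{proof}

\subsection{The two obstructions}

For the solution of \eqref{eq:modified} on $M_{\bv(\alpha)}$, put
\[
J_\sigma=\ve^{-4}\int\langle a\kappa_1+b\kappa_2,T_\sigma\rangle\,dm,\qquad J_t=\ve^{-4}\int\langle a\kappa_1+b\kappa_2,T_t\rangle\,dm .
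\]
On the support of $\kappa_1$, we have $T_\sigma=0$ and $T_t=2ye^{2ty}g_{\Sp^3}$.
Also, $\int\langle\kappa_2,T_\sigma\rangle\,dm>0$ for small $\ve$.
Hence $J_\sigma$ is a positive multiple of $b$, and where $b=0$, the quantity $J_t$ is a positive multiple of $a$.

\begin{proposition}\label{prop:obstructions}
Let $\vartheta_\alpha=\frac74+\frac\alpha6$.
As $\ve\to0$, the following limits hold in $C^2$ with respect to $(\alpha,\sigma,\tau)$:
\begin{align*}
J_\sigma&\to-8\pi^3e^{-\alpha}e^{2\sigma}\big(\vartheta_\alpha e^{2\sigma}-2\big),\\
J_t&\to\alpha\,m_\alpha\tau^2+2\pi^3e^{-\alpha}\big((\tfrac72+2\vartheta_\alpha)e^{4\sigma}-8e^{2\sigma}\big).
\end{align*}
\end{proposition}

\begin{proof}
Pairing \eqref{eq:modified} with $T$ gives
\[
\ve^4J=\int\Big(\langle\cE,T\rangle-\tfrac12\langle h,LT\rangle+\mu\langle\nabla^2\tilde y,T\rangle+\langle Q,T\rangle\Big)dm .
\]
By Lemma~\ref{lem:errors}, \eqref{eq:Q}, and \eqref{eq:size}, the last three terms contribute $O(\ve^{11/2})$.
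The diffeomorphism invariance of $\cS$, together with \eqref{eq:variation}, gives
\[
\p\cS(\tilde g,\tilde f)=-\int\langle\cE,T\rangle\,dm+\int\cF\,(\p-\cL_{\tilde X})\,dm .
\]
The last integral is $O(\ve^6)$ by Lemma~\ref{lem:errors}.
Thus $\ve^4J=-\p\cS(\tilde g,\tilde f)+O(\ve^{11/2})$.
The limits now follow from \eqref{eq:cubic}, \eqref{eq:theta}, and Proposition~\ref{prop:expansion}.
\end{proof}

\subsection{Detecting Einstein metrics}

Define $\ell(V)=\int\chi\,V(y)\,dm$.
By \eqref{eq:size}, the field in \eqref{eq:modified} satisfies
\begin{equation}\label{eq:ell}
\ell(V)=(\alpha+3\tau\ve^2)\int\chi P\,dm+O(\ve^{7/2}).
\end{equation}

\begin{proposition}\label{prop:einstein}
Let $\alpha_0$ and $\ve$ be small.
If the solution of \eqref{eq:modified} has $b=0$ and $\ell(V)=0$, then $a=0$ and $V=0$, so that $\Ric(g)=2g$.
For fixed $\ve$, the same holds for all $\bv$ sufficiently near $\bv(\alpha)$.
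\end{proposition}

\begin{proof}
Apply the Bianchi operator of $g$ to \eqref{eq:modified}.
The pair $(V,a)$ then solves the linear system
\begin{equation}\label{eq:bianchi}
\Delta_gV+\Ric_g(V)=2a\,\cB_g\kappa_1,\qquad\ell(V)=0.
\end{equation}
We show that this system has no non-zero solution.
Otherwise, take solutions along a sequence $(\alpha,\ve)\to0$, normalized by $\sup r|V|+|a|=1$, and pass to limits as in Lemma~\ref{lem:linear}.
On the bubble and at intermediate scales, the limits are harmonic and bounded by a multiple of the inverse radius, so they vanish.

The outer limit extends smoothly to the Einstein product $\Sp^2\times\Sp^3$, where it solves $(\Delta+2)V=2a\,\cB\kappa_1$.
The field $\nabla y$ lies in the kernel of $\Delta+2$, and
\[
\int\langle\cB\kappa_1,\nabla y\rangle=\int\Big(-\langle\kappa_1,\nabla^2y\rangle+\tfrac12\tr\kappa_1\,\Delta y\Big)=-6\int\chi y^2\neq0 .
\]
Hence $a=0$.
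The kernel of $\Delta+2$ consists of sums of Killing fields and gradients of functions with $\Delta u=-4u$.
Its invariant elements are the multiples of $\nabla y$, because the generators of the torus are odd under $-\mathrm{id}_{\R^3}$.
So $\ell(V)=0$ forces $V=0$, contradicting the normalization.
The last assertion holds because injectivity of a Fredholm operator is an open condition.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:crossing}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
Put $n_\alpha=\frac{8\pi^3}3e^{-\alpha}\vartheta_\alpha^{-2}>0$ and take $\tau_1=2\sqrt{n_0/m_0}$.
The limit of $J_\sigma$ in Proposition~\ref{prop:obstructions} has a simple zero at $e^{2\sigma}=2/\vartheta_\alpha$.
For small $\ve$, we can therefore solve $b=0$ for $\sigma$ as a smooth function of $(\alpha,\tau)$, with $\p_\sigma b\neq0$.
Let $\Psi(\alpha,\tau)$ be the resulting value of $J_t$.
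Its zeros give Ricci solitons.
Substituting $8e^{2\sigma}=4\vartheta_\alpha e^{4\sigma}$ and $\frac72-2\vartheta_\alpha=-\frac\alpha3$, we obtain
\begin{equation}\label{eq:limit}
\Psi(\alpha,\tau)\to\alpha\,(m_\alpha\tau^2-n_\alpha)\qquad\text{in }C^2 .
\end{equation}

The crossing in this limit survives for $\ve>0$.
Indeed, by \eqref{eq:ell}, the equation $\ell(V)=0$ defines a curve
\[
\alpha=\alpha_\ve(\tau)=-3\tau\ve^2+O(\ve^{7/2}),
\]
where the estimate holds in $C^2$.
Along this curve, $\p_\tau\ell(V)\neq0$ and $\alpha_\ve'\neq0$.
By Proposition~\ref{prop:einstein}, the metrics on this curve are Einstein and $\Psi$ vanishes there.
Hence
\[
\Psi=(\alpha-\alpha_\ve(\tau))\,\Gamma,\qquad\Gamma(\alpha,\tau)=\int_0^1(\p_\alpha\Psi)\big(s\alpha+(1-s)\alpha_\ve(\tau),\tau\big)\,ds .
\]
By \eqref{eq:limit}, $\Gamma\to m_\alpha\tau^2-n_\alpha$ in $C^1$.
Thus $\Gamma$ vanishes on a curve $\tau=\tau_\ve(\alpha)$ that is $C^1$-close to $\sqrt{n_\alpha/m_\alpha}$, and $\p_\tau\Gamma\neq0$ there.

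Now fix a small $\ve$.
The map $\alpha_\ve\circ\tau_\ve$ is a contraction of $[-\alpha_0,\alpha_0]$ into its interior, so the two curves meet at exactly one point $(\alpha_*,\tau_*)$.
For $\alpha$ near $\alpha_*$, let $e_\alpha$ and $g_\alpha$ be the metrics on $M_{\bv(\alpha)}$ with $\tau=\alpha_\ve^{-1}(\alpha)$ and $\tau=\tau_\ve(\alpha)$, respectively.
They agree at $\alpha_*$.

Suppose that $\alpha\neq\alpha_*$.
The soliton field of $g_\alpha$ has $\ell(V)\neq0$.
If $g_\alpha$ were Einstein, integrating the trace of the soliton equation would give $\Ric=2g_\alpha$, and $V$ would be a Killing field.
Being invariant, it would generate isometries of the hexagon preserving each edge.
These fix the edges pointwise and hence are trivial, so $V=0$.
This contradiction proves (i).

At $g_\alpha$, we have $\p_\tau\Psi=(\alpha-\alpha_\ve(\tau))\p_\tau\Gamma\neq0$.
So $g_\alpha$ corresponds to a non-degenerate zero of the map $(\sigma,\tau)\mapsto(b,a)$.
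Likewise, $e_\alpha$ corresponds to a non-degenerate zero of $(\sigma,\tau)\mapsto(b,\ell(V))$.
Both maps depend smoothly on the rod data, so both zeros persist for $\bv$ near $\bv(\alpha)$.
The first gives a soliton by \eqref{eq:modified}, and the second gives an Einstein metric by Proposition~\ref{prop:einstein}.
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\alpha_j\to\alpha_*$ with $\alpha_j\neq\alpha_*$.
By Lemma~\ref{lem:dense} and Theorem~\ref{thm:crossing}(ii), there are integral data $\bv_j$ arbitrarily near $\bv(\alpha_j)$ whose manifold is $\#_3(\Sp^2\times\Sp^3)$.
This manifold carries an Einstein metric $e_j$ near $e_{\alpha_j}$ and a soliton $g_j$ near $g_{\alpha_j}$.
Since $g_{\alpha_j}$ is not Einstein, we may take $\bv_j$ so close that $g_j$ is not Einstein either.
This proves (i).

We may also arrange that, in the charts of Section~\ref{subsec:toric}, both $e_j$ and $g_j$ converge smoothly to $e_{\alpha_*}$.
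This bounds their curvatures with all derivatives, and gives $\|g_j-e_j\|_{C^k(e_j)}\to0$.
The orbit spaces have bounded diameter.
So do the orbits, because the lattices contain three vectors converging to a basis of $\R^3$.
This proves (ii).

Finally, a Ricci soliton on a closed manifold admits a potential \cite{Pe}, so $\nabla^2f_j=2g_j-\Ric(g_j)$ for some function $f_j$.
This tensor tends to zero in every $C^k$ norm.
Since $df_j$ vanishes somewhere and the diameters are bounded, $df_j$ also tends to zero, which proves (iii).
\end{proof}

\end{document}
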